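# Beyond one quarter: non-vanishing of central $L$-values of prime power level

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix an even weight $k$ and let $N$ be a large prime power. We prove that $L(\frac12,f)\ne0$ for a harmonic proportion at least $0.255$ of the newforms of level $N$ if $k\ge4$, and at least $0.2537$ if $k=2$. This passes the bound $1/4$ of Iwaniec–Sarnak and Balkanova–Frolenkov. The proof uses a mollifier longer than $N^{1/2}$, the dispersion method, and the recently established zero-free half-plane for Dirichlet $L$-functions.

## 1. Introduction

Fix an even integer $k\ge2$. Let $\sum^h$ denote the sum over the newforms $f$ of weight $k$ for $\Gamma_0(N)$, with the harmonic weights $\Gamma(k-1)/((4\pi)^{k-1}\langle f,f\rangle)$. For prime powers $N\to\infty$ the total mass is $\varphi(N)/N+o(1)$. The proportion
$$\mathcal P_k(N)=\frac{N}{\varphi(N)}\sum^h_{L(1/2,f)\ne0}1$$
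is conjectured to tend to $1/2$.

**Previous results.** Kowalski and Michel [KM] obtained the lower bound $1/6$ for prime $N$. Iwaniec and Sarnak [IS] obtained $1/4$ for squarefree $N$ with $\varphi(N)\sim N$. For $N=p^\nu$, Rouymi [R2] obtained $1/6$ as $\nu\to\infty$. Balkanova and Frolenkov [BF] improved this to $\mathcal P_k(p^\nu)\ge\frac14-o(1)$ for $\nu\ge2$, with either $p$ or $\nu$ fixed.

To my knowledge, $1/4$ has not been exceeded in these families without unproved hypotheses. Assuming GRH, including for the $L(s,f)$, Iwaniec, Luo and Sarnak [ILS] obtained $9/32$ for squarefree level.

**Theorem 1.** *Let $c(2)=0.2537$, and $c(k)=0.255$ for even $k\ge4$. For every prime power $N=p^\nu\ge N_0(k)$, with $\nu\ge1$,*
$$\sum^h_{|L(1/2,f)|\ge(\log N)^{-2}}1\ \ge\ c(k)\,\frac{\varphi(N)}N .$$
*In particular $\mathcal P_k(N)\ge c(k)>1/4$.*

The theorem is uniform in $p$ and $\nu$, and it includes prime level. There the forms with root number $+1$ carry half of the mass, so for $k\ge4$ at least $51\%$ of them have a non-zero central value.

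Iwaniec and Sarnak showed that a bound of this shape with any constant above $1/4$ excludes Landau–Siegel zeros. We argue in the opposite direction, starting from the zero-free half-plane $\Re s>7/8$ proved in the 2026 preprint [O]. This is our only unpublished input, and it is used only in Lemma 6.

**Method.** The constant $1/4$ comes from a mollifier of length $N^{1/2}$. Beyond that length one needs cancellation in sums $\sum_l a(l)\tau(l-h)$, where $a$ is the convolution of the mollifier with itself and $h$ is as large as $l$. Zero-free regions control only the major arcs of these sums.

We therefore support the long part of the mollifier on integers with a prime factor in a suitable range. The minor arcs can then be handled by dispersion, keeping both this prime and $h$ inside Cauchy's inequality. Sieve weights impose the support condition without destroying the cancellation coming from the Möbius function.

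The dispersion method is Linnik's [L]. It was combined with GRH to obtain power savings in the Titchmarsh divisor problem in [D] and [ABL]. Restricting to integers with a prime factor in a given range is familiar from [MR]. The diagonalisation in §6 follows [KM] and [R2].

## 2. Notation and quoted results

Throughout, $N=p^\nu$ is large, $\varpi=1-1/p$ and $J=J_{k-1}$. The letters $\ell,r$ denote primes. We write $S(m,n;c)$ for the Kloosterman sum, $S_c(h)=S(h,0;c)$ for the Ramanujan sum, and $\tau(-n)=\tau(n)$. Implied constants may depend on $k$.

Let $\varepsilon>0$ be arbitrarily small. We write $A\prec B$ for $A\ll_\varepsilon N^{O(\varepsilon)}B$. In a bound for a $j$-th derivative the exponent may be $O((j+1)\varepsilon)$ and the constant may depend on $j$. Terms are *negligible* if they contribute $O(N^{-100})$ in total. We freely use the bounds of Weil and Deligne and the multiplicative large sieve [IK].

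**(A) Zero-free half-plane** [O, Theorem 1.1]. *No Dirichlet $L$-function, including $\zeta(s)$, vanishes in $\Re s>7/8$.*

We use two standard consequences, which follow from Littlewood's three-circles argument and the explicit formula. Suppose that $\Re s\ge7/8+\varepsilon$, and that $|s|$, $y$ and the modulus of $\chi$ are at most $N^{O(1)}$. Then
$$L(s,\chi)^{-1}\prec1,\qquad\text{and}\qquad \sum_{r\le y}\chi(r)r^{-s}\prec1\quad\text{if $\chi$ is non-principal}.\tag{1}$$

**(B) Trace formula** ([R1, Remark 4] for $\nu\ge2$; [ILS, §2] for $\nu=1$). For $p\nmid mn$,
$$\sum^h\lambda_f(m)\lambda_f(n)=\kappa\delta_{m,n}+2\pi i^{-k}\sum_q\kappa_q\sum_{q\mid c}\frac{S(m,n;c)}cJ\Big(\frac{4\pi\sqrt{mn}}c\Big)-\mathrm{Old}(m,n).\tag{2}$$
Here $q\in\{N,N/p\}$ if $\nu\ge2$, and $q=N$ if $\nu=1$. We have $\kappa_N=1$, while $\kappa_{N/p}=-1/p$ for $\nu\ge3$ and $\kappa_{N/p}=-1/(p-p^{-1})$ for $\nu=2$. Thus
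$$p\mid q,\qquad \kappa_q\ll q/N,\qquad \kappa:=\sum_q\kappa_q=\varpi+o(1).$$
The term $\mathrm{Old}(m,n)$ occurs only for $\nu=1$. It is a linear combination of the products $\lambda_g(m)\lambda_g(n)$ over the level one eigenforms $g$, with coefficients $O(1/N)$ independent of $m,n$.

**(C) Voronoi summation** [IK, Chapter 4]. Put $\Lambda_c(y)=\log(|y|/c^2)+2\gamma_0$, where $\gamma_0$ is Euler's constant. Put $\mathcal K(z)=-2\pi Y_0(\sqrt z)$ for $z>0$ and $\mathcal K(z)=4K_0(\sqrt{|z|})$ for $z<0$. For $(b,c)=1$ and $g\in C_c^\infty(0,\infty)$,
$$\sum_n\tau(n)e\Big(\frac{bn}c\Big)g(n)=\frac1c\int g\Lambda_c+\frac1c\sum_{n\ne0}\tau(n)e\Big(-\frac{\bar bn}c\Big)\int g(y)\,\mathcal K\Big(\frac{16\pi^2ny}{c^2}\Big)dy.\tag{3}$$

We have $J(t)\ll\min(t^{k-1},t^{-1/2})$, $\mathcal K(z)\ll|z|^{-1/4}$, and
$$(z\partial_z)^j\mathcal K(z)\ll(1+|\log|z||)(1+|z|)^{j/2},\tag{4}$$
with exponential decay as $z\to-\infty$. Both $J(t)$ for $t\ge1$ and $Y_0(t)$ for $t>0$ have the form
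$$\sum_\pm e^{\pm it}F_\pm(t),\qquad t^jF_\pm^{(j)}(t)\ll t^{-1/2}.\tag{5}$$

**(D) Spectral bounds** ([DI, Theorems 2, 8 and 9], with the eigenvalue bound $\lambda_1\ge\frac14-(\frac7{64})^2$ of [KS]). Let $0<Z\le1$, and let $g$ be smooth and supported in $[Z/2,2Z]$, with $g^{(j)}\ll Z^{-j}$. Then
$$\sum_{m\asymp X}\sum_{n\asymp X'}a_mb_n\sum_{q\mid c}\frac{S(m,n;c)}c\,g\Big(\frac{4\pi\sqrt{mn}}c\Big)\ll\frac{(qXX')^\varepsilon}{Z^{7/32+\varepsilon}}\Big(1+\frac Xq\Big)^{1/2}\Big(1+\frac{X'}q\Big)^{1/2}\|a\|_2\|b\|_2.\tag{6}$$
Also
$$\sum^h\Big|\sum_{l\le N^{2/3}}a_l\lambda_f(l)\Big|^2\ll\|a\|_2^2.\tag{7}$$

## 3. Twisted moments

The first moment is essentially known (see [Be], [BF]). We include a proof that covers all our cases.

**Lemma 2.** *If $l\le N$ and $p\nmid l$, then*
$$\sum^h\lambda_f(l)L(\tfrac12,f)-\kappa l^{-1/2}\prec l^{1/2}/N.$$

*Proof.* Let $V_1(y)=\Gamma(k/2)^{-1}\int_{2\pi y}^\infty t^{k/2-1}e^{-t}dt=1+O(y)$. Up to a negligible error, the unbalanced approximate functional equation gives
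$$L(\tfrac12,f)=\sum_n\lambda_f(n)n^{-1/2}V_1(n/N^{1+\varepsilon}).$$
The terms with $p\mid n$ vanish if $\nu\ge2$. They are $\prec1/N$ if $\nu=1$, since then $|\lambda_f(p)|=p^{-1/2}$.

Apply (2) to the other terms. The diagonal gives $\kappa l^{-1/2}+O(l^{1/2}/N)$. The old forms give $\prec1/N$, by Mellin inversion and the holomorphy of $L(s,g)$. By Weil's bound, the moduli $c>N^{10}$ give $O(1/N)$.

For $c\le N^{10}$ and $y\le N^{1+2\varepsilon}$ we have
$$\sum_{n\le y,\ p\nmid n}S(l,n;c)\prec c.$$
To see this, open the Kloosterman sum and sum the geometric series over all $n$ and over $p\mid n$. The second series degenerates only if $c=p$. In that case $\nu\le2$, and the terms with $p\mid n$ total $-\lfloor y/p\rfloor\prec p$.

Since $J(t)/t$ has bounded variation on $(0,\infty)$, the weight multiplying $S(l,n;c)/c$ has total variation $O(\sqrt l/c)$ in $n$. The remaining terms therefore contribute
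$$\prec\sum_q\frac qN\sum_{q\mid c,\ c\le N^{10}}\frac{\sqrt l}c\prec\frac{\sqrt l}N.\qquad\square$$

For the second moment, the functional equation gives
$$L(\tfrac12,f)^2=2\sum_n\frac{\tau(n)\lambda_f(n)}{\sqrt n}V\Big(\frac nN\Big),$$
$$V(y)=\frac1{2\pi i}\int_{(1)}\frac{\Gamma(\frac k2+s)^2}{\Gamma(\frac k2)^2}\,\zeta(1+2s)(1-p^{-1-2s})(4\pi^2y)^{-s}\frac{ds}s .$$
We have $y^jV^{(j)}(y)\ll(1+|\log y|)(1+y)^{-A}$ for every $A$. Moving the contour to $\Re s=-1/2$ gives
$$2V(y)=\varpi(\log(1/y)+C_p)+V^*(y),\qquad C_p\ll1,\qquad y^jV^{*(j)}(y)\ll y^{1/2},\tag{8}$$
uniformly in $p$ and $y>0$. For $p\nmid l$, define $\mathcal E(l)$ by
$$\sum^h\lambda_f(l)L(\tfrac12,f)^2=\kappa\varpi\frac{\tau(l)}{\sqrt l}\Big(\log\frac Nl+C_p\Big)+\mathcal E(l).\tag{9}$$

We now express averages of $\mathcal E(l)$ through shifted divisor sums. Transformations of this kind go back to Kuznetsov, Bykovskii and [IS].

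**Proposition 3.** *Let $1\le x\le N^{16/15}$, $H=x/N$ and $1\le T_0\le N^{1/10}$. Let $a(l)\prec1$ be supported on the integers $l\in[x,4x]$ prime to $p$. Up to an error*
$$\prec N^{-1/5}+(1+\sqrt H)\,T_0^{-25/64},\tag{10}$$
*the sum $\sum_la(l)l^{-1/2}\mathcal E(l)$ is a sum of $\prec1$ expressions of the forms*
$$\mathcal D=\frac{\sqrt H}x\sum_la(l)\tau(l)W(l),\qquad \mathcal S=\frac1{xT^{k/2}}\sum_{h\ne0}\gamma(h)\sum_la(l)\tau(l-h)w_h(l-h).$$
*The data satisfy the following conditions.*

1. *$W$ is smooth and supported in $[x/2,5x]$, with $W^{(j)}\prec x^{-j}$.*
2. *$1\le T\le T_0$. The coefficients $\gamma(h)\ge0$ are supported on $|h|\prec xT$, with $\gamma(h)\prec1$ and $\sum_{h\ne0}\gamma(h)\prec HT$.*
3. *For some $1\le Y\prec xT$, each $w_h$ is smooth and supported where $Y/2\le|n|\le2Y$ and $x/2\le n+h\le5x$. It satisfies $w_h^{(j)}\prec U^{-j}$, where $U=\min(x,Y)$.*

*Proof.* As in Lemma 2, we discard the terms with $p\mid n$, apply (2), and discard the old forms. This costs $\prec\sqrt x/N$. By (8), the diagonal gives the main term of (9) and a term of type $\mathcal D$. It remains to treat
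$$\kappa_q\sum_l\frac{a(l)}{\sqrt l}\sum_{q\mid c}\frac1c\sum_{p\nmid n}\frac{\tau(n)}{\sqrt n}V\Big(\frac nN\Big)S(l,n;c)\,J\Big(\frac{4\pi\sqrt{ln}}c\Big).\tag{11}$$

*Step 1: removing the condition $p\nmid n$.* If $p\mid n$ and $p^2\mid c$, then $S(l,n;c)=0$. If $c=pc'$ with $p\nmid c'$, then $q=p\ge\sqrt N$, and for $p\mid n$ we have $|S(l,n;c)|\le\tau(c')\sqrt{c'(l,c')}$. Using $J(t)\ll\min(1,t)$, the added terms are
$$\prec\frac pN\cdot\sqrt x\cdot\frac{\sqrt N}p\cdot\frac1p\Big(\frac{\sqrt{xN}}p\Big)^{1/2}\le\frac{x^{3/4}}N\le N^{-1/5}.$$

*Step 2: small arguments of $J$.* Fix a smooth $\psi$ supported in $[1/2,2]$ with $\sum_{Z\in2^{\mathbb Z}}\psi(t/Z)=1$, and split $J(t)=\sum_ZJ(t)\psi(t/Z)$. By (6), applied to dyadic ranges of $n$, the pieces with $Z<T_0^{-1/2}$ contribute
$$\prec\frac qN\Big(1+\frac xq\Big)^{1/2}\Big(\frac Nq\Big)^{1/2}\sum_{Z<T_0^{-1/2}}Z^{k-1-7/32-\varepsilon}\prec(1+\sqrt H)\,T_0^{-25/64}.$$

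*Step 3: Voronoi summation.* Fix $Z\ge T_0^{-1/2}$ and put $T=\max(1,Z^{-2})$. By the decay of $V$ we may restrict to $cZ\le N^\varepsilon\sqrt{xN}$. This leaves $\prec1$ values of $Z$. Open the Kloosterman sum, apply (3) to the sum over $n$, and substitute $t=4\pi\sqrt{ly}/c$. We shall use
$$|S_c(h)|\le(c,h),\qquad \sum_{0<|h|\le X}|S_c(h)|\le2X\tau(c).\tag{12}$$

The first term of (3) contributes
$$\prec\frac qN\cdot\frac{\sqrt Z}x\sum_{q\mid c}\frac1c\sum_{l\le4x}|S_c(l)|\prec\frac{\sqrt Z}N\prec N^{-1/5}.$$
Writing the dual variable as $l-h$, the other terms give
$$\frac{\kappa_q}{2\pi}\sum_l\frac{a(l)}l\sum_{q\mid c}\sum_{h\ne l}\frac{S_c(h)}c\,\tau(l-h)\,\Phi_{c,h}(l),\tag{13}$$
where
$$\Phi_{c,h}(l)=\int V\Big(\frac{c^2t^2}{16\pi^2lN}\Big)\psi\Big(\frac tZ\Big)J(t)\,\mathcal K(t^2z)\,dt,\qquad z=1-\frac hl.$$

*Step 4: the weights.* We claim that, after discarding negligible terms, $|h|\prec xT$ and
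$$\Phi_{c,h}^{(j)}(l)\prec T^{-k/2}\min(x,|l-h|)^{-j}\tag{14}$$
for real $l\in[x/2,5x]$ with $|l-h|\ge1/2$.

Suppose first that $Z\le N^{2\varepsilon}$. The terms with $Z^2|z|>N^{6\varepsilon}$ are negligible. For $z>0$ this follows from (5) and integration by parts, and for $z<0$ from exponential decay. So we keep only $|h|\ll xTN^{6\varepsilon}$, and then $t^2|z|\prec1$. Now (14) follows from (4), from $J(t)\ll t^{k-1}$, and from
$$\partial_l^j\log|z|\ll\min(x,|l-h|)^{-j}\qquad(j\ge1).$$

Suppose next that $Z>N^{2\varepsilon}$. Insert (5) and integrate by parts in $t$. Everything is negligible except the terms with phase $\pm t(1-\sqrt z)$ in the range $|h|\ll xN^\varepsilon/Z$. There the amplitude and its derivatives $(l\partial_l)^j$ are $\prec1/Z$. The same derivatives of the phase are $\ll Z|h|/x\prec1$. This gives (14) again.

*Step 5: collecting terms.* There are $\prec\sqrt{xN}/(qZ)$ moduli $c$, and $T^{-k/2}\le Z$. Hence the term $h=0$ of (13) is of type $\mathcal D$.

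For the retained $h\ne0$, put
$$\gamma(h)=|\kappa_q|\sum_{q\mid c,\ cZ\le N^\varepsilon\sqrt{xN}}\frac{|S_c(h)|}c .$$
Condition 2 follows from (12). Finally, insert a smooth cutoff in $l$ equal to $1$ on $[x,4x]$, and the partition $\sum_{Y=1,2,4,\dots}\psi(|l-h|/Y)$. By (14), each resulting piece is of type $\mathcal S$. $\square$

The trivial bounds are
$$\mathcal D\prec\sqrt H,\qquad \mathcal S\prec H.\tag{15}$$
They suffice for mollifiers shorter than $N^{1/2}$.

## 4. A bilinear estimate

Put $Q=N^{1/7}$. For $n\ne0$ define
$$\tau^\sharp(n)=\sum_{d\le Q}\frac{S_d(n)}d\Lambda_d(n),\qquad\tau^\flat=\tau-\tau^\sharp.$$
Since $S_d(n)=\sum_{v\mid(d,n)}v\mu(d/v)$, we have
$$\tau^\sharp(n)=\sum_{v\mid n,\ v\le Q}(A_v\log|n|+B_v),\qquad A_v,B_v\prec1.\tag{16}$$
In particular $\tau^\flat(n)\prec1$ for $0<|n|\le N^{O(1)}$.

**Lemma 4.** *Let $1\le U\le Y\le N^2$ and $c\le N^2$. Let $w$ be smooth with $w^{(j)}\prec U^{-j}$, supported on a subset of $\{Y/2\le|n|\le2Y\}$ of measure $O(U)$. For every integer $b$,*
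$$\sum_{n\equiv b\ (c)}\tau^\flat(n)w(n)\prec\frac Uc\sum_{d\mid c,\ d>Q}\frac{(b,d)}d+\Big(\frac{cY}U\Big)^{1/2}+Q.$$

*Proof.* By symmetry we may assume that $w$ is supported on $n>0$. Detecting the congruence with additive characters and applying (3) gives
$$\sum_{n\equiv b\ (c)}\tau(n)w(n)=\sum_{d\mid c}\frac{S_d(b)}{cd}\int w\Lambda_d+\sum_{d\mid c}\frac1{cd}\sum_{n\ne0}\tau(n)S(b,n;d)\int w(y)\,\mathcal K\Big(\frac{16\pi^2ny}{d^2}\Big)dy.$$
The last integral is $\prec U(|n|Y/d^2)^{-1/4}$. By partial integration it is negligible unless $|n|\prec d^2Y/U^2$. Weil's bound then shows that the second term is
$$\prec\sum_{d\mid c}\frac{U}{cY^{1/4}}\Big(\frac{d^2Y}{U^2}\Big)^{3/4}\prec\Big(\frac{cY}U\Big)^{1/2}.$$

The periodic function $S_d(n)1_{n\equiv b\,(c)}$ has mean $S_d(b)/c$ if $d\mid c$, and mean $0$ otherwise. Its sum over an interval differs from the mean times the length by $O(\sum_{v\mid d}v)$. Since $\int|w'|\prec1$, partial summation gives
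$$\sum_{n\equiv b\ (c)}\tau^\sharp(n)w(n)-\sum_{d\mid c,\ d\le Q}\frac{S_d(b)}{cd}\int w\Lambda_d\prec Q.$$
Subtracting proves the lemma. $\square$

**Proposition 5.** *Let $N^{9/10}\le x\le N^{16/15}$ and $1\le R\le N^{1/8}$. Let $T,Y,\gamma,w_h$ be as in Proposition 3, and put $G=\sum_{h\ne0}\gamma(h)$. For any $\alpha_m,\beta_r\prec1$, with $r$ running over primes,*
$$\sum_m\alpha_m\sum_{R<r\le2R}\beta_r\sum_{h\ne0}\gamma(h)\,(\tau^\flat w_h)(mr-h)\prec x\bigg(\sqrt{\frac GR}+\frac GR+\frac G{\sqrt Q}+\frac{GR^{3/4}T^{5/8}}{x^{1/8}}\bigg).$$

*Proof.* Only $m\le5x/R$ occur, so the terms with $r\mid h$ contribute $\prec xG/R$. Let $\mathcal B$ be the sum of the other terms. Cauchy's inequality in $m$ gives
$$|\mathcal B|^2\prec\frac xR\sum_{r_1\nmid h_1}\ \sum_{r_2\nmid h_2}\gamma(h_1)\gamma(h_2)\,|\mathcal C|,\qquad \mathcal C=\sum_{m\in\mathbb Z}(\tau^\flat w_{h_1})(n_1)\,(\tau^\flat w_{h_2})(n_2),$$
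where $n_i=mr_i-h_i$. Put
$$D=r_2h_1-r_1h_2=r_1n_2-r_2n_1.$$

If $D=0$, then $r_1=r_2$ and $h_1=h_2$. Since $\mathcal C\prec x/R$ and $\gamma(h)\prec1$, these terms contribute $\prec x^2G/R$ to $|\mathcal B|^2$. It therefore suffices to prove that
$$\mathcal C\prec\frac x{RQ}+x^{3/4}R^{1/2}T^{5/4}\qquad(D\ne0).\tag{17}$$

Choose a smooth $\eta$ on $(0,\infty)$ with $\eta(y)+\eta(1/y)=1$ and $\eta(y)=0$ for $y\ge2$. Then $\tau(n)=2\sum_{v\mid n}\eta(v/\sqrt{|n|})$. Together with (16), this gives on the support of $w_{h_1}$
$$\tau^\flat(n_1)=\sum_{v\mid n_1,\ v\le X}\eta_v(n_1),\qquad \eta_v^{(j)}\prec Y^{-j},\qquad X=\max(Q,3\sqrt Y)\prec\sqrt{xT}.$$

Fix $v$. As $r_1\nmid h_1$, the condition $v\mid n_1$ is insoluble if $r_1\mid v$. Otherwise it determines $m$ modulo $v$, so $n_2$ runs over one class $b$ modulo $vr_2$. This class satisfies
$$r_2\nmid b,\qquad r_1b\equiv D\pmod v.\tag{18}$$
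We have $n_1=(r_1n_2-D)/r_2$ and $r_1\asymp r_2$. So the weight $\eta_v(n_1)w_{h_1}(n_1)w_{h_2}(n_2)$, as a function of $n_2$, satisfies the hypotheses of Lemma 4.

Apply that lemma with $c=vr_2$ and sum over $v\le X$. Since $Y/U\prec T$ and $Q\le x^{1/4}$, its last two terms give
$$\prec X\big((XRT)^{1/2}+Q\big)\prec x^{3/4}R^{1/2}T^{5/4}.$$

Every divisor of $vr_2$ is $d$ or $dr_2$ with $d\mid v$. By (18), its greatest common divisor with $b$ is at most $(d,D)$. So the first term of Lemma 4 gives
$$\prec\frac xR\bigg(\sum_{d>Q}\frac{(d,D)}{d^2}+\frac1{r_2}\sum_{d>Q/r_2}\frac{(d,D)}{d^2}\bigg)\prec\frac x{RQ}.$$
Here we used $\sum_{d>y}(d,D)d^{-2}\ll\tau(D)/y$, valid for all $y>0$. This proves (17). $\square$

## 5. The second moment beyond length $N^{1/2}$

Put $(b_k,K)=(7,13)$ if $k\ge4$, and $(b_2,K)=(67/5,10)$ if $k=2$. Define
$$\xi_i=\frac i{200},\qquad \rho_i=\min\Big(\frac18,\frac{1-b_k\xi_i}6\Big)\qquad(0\le i\le K).$$
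Then $\xi_i\le0.065$ and $\rho_i\ge\xi_i+0.005$.

Fix $0<\delta<10^{-3}$, and take $\varepsilon$ small in terms of $\delta$. For $1\le i\le K$, let $I_i$ be the set of primes $r\ne p$ with
$$N^{\xi_i+\delta}<r\le N^{\rho_i-\delta}.$$
Thus $I_1\supset\dots\supset I_K$. Let $\omega_i(n)$ be the number of primes in $I_i$ dividing $n$.

A *block* of length $L\ge1$ is a sequence
$$\alpha(l)=\mu(l)\frac l{\varphi(l)}\binom{\omega_i(l)}j1_{(l,b)=1}1_{l\in\mathcal I},$$
where $j\in\{0,1,2\}$, $p\mid b$, $b\le N^2$, and $\mathcal I\subset[L,2L)$ is an interval. It is *admissible* if either

- $L\le N^{1/2-\delta}$, or
- $j\ge1$ and $L\le N^{(1+\xi_i)/2}$.

**Lemma 6.** *Let $\alpha$ be an admissible block of length $L$, and let $g,v,|t|\le N^2$. If $F$ is a non-principal character of modulus at most $N$, then*
$$\sum_{(l,v)=1}\alpha(gl)F(l)\,l^{it}\prec(L/g)^{7/8}.$$
*If $F=1$ or $F=\tau$, the sum is $\prec(L/g)^{7/8}N^{1/32}$.*

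*Proof.* Only $l$ prime to $g$ contribute, so $\omega_i(gl)=\omega_i(g)+\omega_i(l)$. By Vandermonde's identity, it suffices to bound partial sums of length at most $2L/g$, twisted by $l^{it}$, of the coefficients of
$$\sum_{(l,bgv)=1}\mu(l)\frac l{\varphi(l)}\binom{\omega_i(l)}{j'}\frac{F(l)}{l^s}=E_{j'}(s)\prod_{\ell\nmid bgv}(1+z_\ell),\qquad z_\ell=-\frac{F(\ell)\ell^{1-s}}{\ell-1}.$$
Here $j'\le2$, and $E_{j'}$ is the $j'$-th elementary symmetric function of the numbers $z_r/(1+z_r)$ with $r\in I_i$ and $r\nmid bgv$.

Let $\Re s\ge7/8+\varepsilon$ and $|s|\le N^{O(1)}$. The product is $L(s,F)^{-1}$, $\zeta(s)^{-1}$ or $\zeta(s)^{-2}$, times a holomorphic function that is $\prec1$. By (A) and (1), it is holomorphic and $\prec1$.

Only boundedly many primes of $I_i$ divide $bgv$. Hence
$$E_1(s)=-\sum_{r\in I_i}F(r)r^{-s}+O(1),\qquad E_2(s)=\tfrac12E_1(s)^2+O(1).$$
For a non-principal character, $E_1\prec1$ by (1). In the other cases $E_1\ll N^{1/64}$ trivially, since $r\le N^{1/8}$. Perron's formula, truncated at height $N^3$ and shifted to $\Re s=7/8+\varepsilon$, completes the proof. $\square$

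**Theorem 7.** *For any two admissible blocks $\alpha_1,\alpha_2$,*
$$\sum_{l_1,l_2}\frac{\alpha_1(l_1)\alpha_2(l_2)}{\sqrt{l_1l_2}}\,\mathcal E(l_1l_2)\ll_\delta N^{-\delta/10}.$$

*Proof.* Let the lengths be $L_1\ge L_2$. Apply Proposition 3 with $a=\alpha_1*\alpha_2$ and $x=L_1L_2\le N^{1.065}$. If $x\le N^{1-2\delta}$, take $T_0=N^\delta$ and use (15).

Now suppose that $x>N^{1-2\delta}$. Then $L_1>N^{1/2-\delta}$, so the parameters $i,j$ of $\alpha_1$ satisfy $j\ge1$ and $H\le N^{\xi_i}$. Take
$$T_0=N^{32\xi_i/25+\delta}\le N^{1/10}.$$
The error (10) is then $\prec N^{-25\delta/64}$. Split $\mathcal S=\mathcal S^\sharp+\mathcal S^\flat$ according to $\tau=\tau^\sharp+\tau^\flat$.

*The terms $\mathcal D$.* Use Mellin inversion for $W$, the identity
$$\tau(l_1l_2)=\sum_{g\mid(l_1,l_2)}\mu(g)\tau(l_1/g)\tau(l_2/g),\tag{19}$$
and Lemma 6 with $F=\tau$. This gives
$$\mathcal D\prec\frac{\sqrt H}x\,x^{7/8}N^{1/16}=x^{3/8}N^{-7/16}\le N^{-\delta}.$$

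*The terms $\mathcal S^\sharp$.* We first show that, for $0<|h|\le N^2$ and $|t|\le N^2$,
$$\sum_{v\le Q}\Big|\sum_{l\equiv h\ (v)}a(l)l^{it}\Big|\prec x^{15/16}+x^{7/8}N^{1/16}.\tag{20}$$

Fix $g=(v,h)$, $g_1=(g,l_1)$ and $g_2=g/g_1$. There are $\prec1$ choices, since $g\mid h$. The congruence $l_1l_2\equiv h\pmod v$ becomes
$$l_1=g_1l_1',\qquad l_2=g_2l_2',\qquad (l_1',g_2)=1,\qquad l_1'l_2'\equiv h/g\pmod{v/g}.$$
The last class is reduced. Expand it in characters, and write $v/g=v_0v_1$, where $v_0$ is the conductor. Since $\sum_{v_1\le Q}1/\varphi(v_1)\prec1$, it suffices to bound, for fixed $v_1$,
$$\sum_{v_0\le Q}\frac1{\varphi(v_0)}\sum_{\substack{\chi\bmod v_0\\ \text{primitive}}}\Big|\sum_{(l,g_2v_1)=1}\alpha_1(g_1l)\chi(l)l^{it}\Big|\,\Big|\sum_{(l,v_1)=1}\alpha_2(g_2l)\chi(l)l^{it}\Big|.$$

By Lemma 6, the term $v_0=1$ is $\prec x^{7/8}N^{1/16}$, and the range $1<v_0\le x^{1/16}$ gives $\prec x^{15/16}$. By the large sieve, a range $E<v_0\le2E$ with $x^{1/16}\le E\le Q$ gives
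$$\prec\frac{\sqrt x}E(E+\sqrt{L_1})(E+\sqrt{L_2})\ll Q\sqrt x+\sqrt{xL_1}+\frac xE\ll x^{15/16},$$
because $Q\le x^{1/4}$ and $L_1\le x^{3/5}$. This proves (20).

As functions of $l$, both $w_h(l-h)$ and $w_h(l-h)\log|l-h|$ have Mellin transforms $\prec(U/x)(1+|t|U/x)^{-A}$ on the imaginary axis, for every fixed $A$. These transforms have $L^1$ norm $\prec1$, and the range $|t|>N^2$ is negligible. So (16), (20) and $\sum\gamma(h)\prec HT$ give
$$\mathcal S^\sharp\prec N^{-1}\big(x^{15/16}+x^{7/8}N^{1/16}\big)\ll N^{-0.0015}\le N^{-\delta}.$$

*The terms $\mathcal S^\flat$.* For squarefree $l_1$ and $j\ge1$,
$$\binom{\omega_i(l_1)}j=\frac1j\sum_{l_1=rl',\ r\in I_i}\binom{\omega_i(l')}{j-1}.$$
Thus $\alpha_1$ is a convolution of a sequence in $r\in I_i$ with a sequence in $l'$, subject to the two conditions $r\nmid l'$ and $rl'\in\mathcal I$.

Dropping the first condition changes $a(l)$ by $\prec1$, and only when $r^2\mid l$ for some $r\in I_i$. There are $O(xN^{-\xi_i-\delta})$ such $l$, so the cost is $\prec HN^{-\xi_i-\delta}\le N^{-\delta}$.

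To remove the second, choose a smooth function that agrees with $1_{\mathcal I}$ at the integers and whose Mellin transform has $L^1$ norm $O(\log N)$ on the imaginary axis. Mellin inversion then separates $r$ from $l'$.

Now put $m=l'l_2$ and split $r$ into dyadic ranges, with $N^{\xi_i+\delta}\le R\le N^{\rho_i-\delta}$. Proposition 5, with $G\prec HT$, gives
$$\mathcal S^\flat\prec N^{-\delta}+\max_R\bigg(\sqrt{\frac HR}+\frac HR+\frac H{\sqrt Q}+\Big(\frac{H^7R^6T^{13-4k}}N\Big)^{1/8}\bigg).$$
The first three terms in the maximum are at most $N^{-\delta/2}$. If $k\ge4$, then
$$H^7R^6T^{13-4k}\le N^{7\xi_i+6\rho_i-6\delta}\le N^{1-6\delta}.$$
If $k=2$, then
$$H^7R^6T^5\le N^{67\xi_i/5+6\rho_i-\delta}\le N^{1-\delta}.$$
In both cases $\mathcal S^\flat\prec N^{-\delta/8}$. $\square$

## 6. The mollifier

### 6.1. Definition

For $1\le i\le K$ put
$$\theta_i=\log\frac{\rho_i-\delta}{\xi_i+\delta},\qquad P_i(w)=\frac{(1+\theta_i)w-\binom w2}{1+\theta_i+\theta_i^2/2},\qquad \sigma_i=1-\frac1{1+\theta_i+\theta_i^2/2}.$$
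By Mertens' theorem, $\sum_{r\in I_i}1/r=\theta_i+o(1)$. The function $1-P_i(\omega_i(n))$ is a Selberg sieve weight for the primes of $I_i$. Note that $P_i(0)=0$.

Let $\mathcal N_0=[1,N^{1/2-\delta}]$, and $\mathcal N_i=(N^{(1+\xi_{i-1})/2},N^{(1+\xi_i)/2}]$ for $1\le i\le K$. For squarefree $n$ prime to $p$, define
$$y_n=1\quad(n\in\mathcal N_0),\qquad y_n=P_i(\omega_i(n))\quad(n\in\mathcal N_i,\ 1\le i\le K).$$
Put $y_n=0$ for all other $n$. Since $\omega_i(n)\le200$ for $n\le N$, the $y_n$ are bounded independently of $\delta$. Our mollifier is
$$M(f)=\sum_l\frac{u_l\lambda_f(l)}{\sqrt l},\qquad u_l=\mu(l)\,l\sum_m\frac{\tau(m)y_{lm}}{\varphi(lm)}.$$
Its length is at most $N^{0.5325}$, and $u_l\ll(l/\varphi(l))\log^2N$.

**Lemma 8.** *For each $d$, the sequence $l\mapsto u_{dl}$ is a linear combination of admissible blocks. The absolute values of the coefficients have sum $\prec1$.*

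*Proof.* Fix $m$ and the range $\mathcal N_i$ containing $dlm$. Take $b=dmp$ and split $l$ dyadically. If $i=0$, then $l\le N^{1/2-\delta}$.

If $i\ge1$, expand $P_i(\omega_i(dm)+\omega_i(l))$ in the basis $\binom{\omega_i(l)}j$ with $j\le2$. The coefficients are bounded, and the terms with $j\ge1$ give admissible blocks. The coefficient for $j=0$ is $P_i(\omega_i(dm))$. It vanishes unless $dm>N^{\xi_i+\delta}$, and in that case $l\le N^{1/2-\delta}$.

Finally, $\frac d{\varphi(d)}\sum_{m\le N}\tau(m)/\varphi(m)\prec1$. $\square$

### 6.2. The mollified moments

Lemma 2 and the identity $\mu*\tau=1$ give
$$\mathcal M_1:=\sum^hL(\tfrac12,f)M(f)=\kappa\sum_n\frac{y_n}{\varphi(n)}+o(1).\tag{21}$$

The Hecke relations, (9), Lemma 8 and Theorem 7 give
$$\mathcal M_2:=\sum^hL(\tfrac12,f)^2M(f)^2=\kappa\varpi\big((\log N+C_p)\mathcal F(0)+\mathcal F'(0)\big)+o(1),\tag{22}$$
where
$$\mathcal F(s)=\sum_d\frac1d\sum_{l_1,l_2}\frac{u_{dl_1}u_{dl_2}\tau(l_1l_2)}{(l_1l_2)^{1+s}}.$$

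By (19),
$$\mathcal F(s)=\sum_n\frac1n\prod_{\ell\mid n}(1-\ell^{-1-2s})\bigg(\sum_m\frac{\tau(m)u_{nm}}{m^{1+s}}\bigg)^2.$$
Inserting the definition of $u_l$, the inner sum equals
$$\mu(n)\,n\sum_v\frac{\tau(v)y_{nv}}{\varphi(nv)}\prod_{\ell\mid v}(1-\ell^{-s}).$$
Only $v=1$ contributes to its value at $s=0$, and only prime $v$ contribute to its derivative there. Since $\sum_{\ell\mid n}\log\ell/(\ell-1)\ll\log\log N$, we obtain
$$\mathcal F(0)=\sum_n\frac{y_n^2}{\varphi(n)},\qquad \mathcal F'(0)=4\sum_{n,\ell}\frac{y_ny_{n\ell}\log\ell}{\varphi(n\ell)}+O(\log N\log\log N).\tag{23}$$

**Lemma 9.** *Let $1\le i'\le i\le K$ and $N^{1/2}\le X\le X'\le N$. Let $b=p$, or $b=p\ell$ for a prime $\ell$. Let $\Psi(n)$ be either $P_i(\omega_i(n))$ or $P_i(\omega_i(n))P_{i'}(\omega_{i'}(n))$. Then, uniformly,*
$$\sum_{\substack{X<n\le X'\\(n,b)=1}}\frac{\mu^2(n)}{\varphi(n)}\Psi(n)=\sigma_i\frac{\varphi(b)}b\log\frac{X'}X+o(\log N).$$

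*Proof.* Expand $\Psi(n)$ as a combination, with bounded coefficients, of the indicators $1_{d\mid n}$. Here $d$ is a product of at most four distinct primes of $I_{i'}$, so $d\le N^{1/2}\le X$.

We use the standard estimate
$$\sum_{n\le y,\ (n,v)=1}\frac{\mu^2(n)}{\varphi(n)}=\frac{\varphi(v)}v\log y+O(1),$$
valid for $y\ge1$ when $v$ has boundedly many prime factors. It shows that, for $(d,b)=1$, the multiples of $d$ in our sum have total weight $\frac{\varphi(b)}{bd}(\log(X'/X)+O(1))$.

By Mertens' theorem, the sum in the lemma is therefore $\frac{\varphi(b)}b\log(X'/X)\,\mathbb E\Psi+o(\log N)$. In this expectation $\omega_i,\omega_{i'}$ are replaced by Poisson variables $\Pi,\Pi'$ of means $\theta_i,\theta_{i'}$, with $\Pi'-\Pi$ independent of $\Pi$.

From $\mathbb E\binom\Pi j=\theta_i^j/j!$ one computes directly that
$$\mathbb EP_i(\Pi)=\sigma_i,\qquad \mathbb EP_{i'}(\Pi'+1)=\mathbb EP_{i'}(\Pi'+2)=1.$$
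Hence, for $j=1,2$,
$$\mathbb E\Big[\binom\Pi jP_{i'}(\Pi')\Big]=\frac{\theta_i^j}{j!}\,\mathbb EP_{i'}(\Pi'+j)=\mathbb E\binom\Pi j.$$
Since $P_i$ has no constant term, $\mathbb E[P_i(\Pi)P_{i'}(\Pi')]=\mathbb EP_i(\Pi)=\sigma_i$. $\square$

Put
$$A=\frac1{200}\sum_{i=1}^K\sigma_i,\qquad B=\frac1{200^2}\sum_{i=1}^K\big(i-\tfrac12\big)\sigma_i.$$
Below, $N$ is large in terms of $\delta$, and the constants in $O(\delta)$ are absolute. Lemma 9 and partial summation give
$$\sum_n\frac{y_n^j}{\varphi(n)}=\varpi\Big(\frac{1+A}2+O(\delta)\Big)\log N\qquad(j=1,2),\tag{24}$$
$$4\sum_n\frac{y_n\log n}{\varphi(n)}=\varpi\Big(\frac12+A+B+O(\delta)\Big)\log^2N.\tag{25}$$

Since $\log n=\sum_{\ell\mid n}\log\ell$ for squarefree $n$, the left side of (25) differs from the main term of $\mathcal F'(0)$ in (23) by
$$4\sum_{\ell\le N}\frac{\log\ell}{\ell-1}\sum_{\ell\nmid n}\frac{y_{n\ell}(1-y_n)}{\varphi(n)}.$$
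We estimate this in three ranges of $n$.

- The terms with $n\in\mathcal N_0$ vanish.
- The terms with $N^{1/2-\delta}<n\le N^{1/2}$ give $O(\delta\log^2N)$.
- In the remaining terms, $n\in\mathcal N_{i'}$ and $n\ell\in\mathcal N_i$ with $1\le i'\le i$. Then $\ell\le N^{\xi_i/2}$, so $\omega_i(n\ell)=\omega_i(n)$. By Lemma 9 the sum over $n$ is $o(\log N)$, uniformly in $\ell$.

The difference is thus $O(\delta\log^2N)$. Combining (21)–(25), we obtain
$$\mathcal M_1=\kappa\varpi\Big(\frac{1+A}2+O(\delta)\Big)\log N,\qquad \mathcal M_2=\kappa\varpi^2\Big(1+\frac32A+B+O(\delta)\Big)\log^2N.$$

### 6.3. Proof of Theorem 1

By (7), $\sum^hM(f)^2\ll\sum_lu_l^2/l\ll\log^5N$. So the forms with $|L(\frac12,f)|<(\log N)^{-2}$ contribute $O(\sqrt{\log N})$ to $\mathcal M_1$. Cauchy's inequality and $\kappa=\varpi+o(1)$ now give
$$\sum^h_{|L(1/2,f)|\ge(\log N)^{-2}}1\ \ge\ \varpi\bigg(\frac{(1+A)^2}{4+6A+4B}-O(\delta)\bigg).\tag{26}$$

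The fraction is continuous in $\delta$, increasing in $A$ and decreasing in $B$. At $\delta=0$,
$$\theta_i=\log\min\Big(\frac{25}i,\frac{200-b_ki}{6i}\Big),$$
and the values of $\lfloor1000\sigma_i\rfloor$ are as follows.

| $i$ | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 | 11 | 12 | 13 |
|---|---|---|---|---|---|---|---|---|---|---|---|---|---|
| $k\ge4$ | 893 | 851 | 813 | 778 | 743 | 709 | 675 | 629 | 577 | 517 | 449 | 371 | 280 |
| $k=2$ | 893 | 851 | 813 | 774 | 722 | 657 | 575 | 467 | 314 | 90 | | | |

For $k\ge4$ this gives $A\ge0.041425$ and $B\le0.00114$. The fraction in (26) is then at least
$$\frac{1.041425^2}{4.25311}>0.255.$$
For $k=2$ it gives $A\ge0.03078$ and $B\le0.00061$. The fraction is then at least
$$\frac{1.03078^2}{4.18712}>0.2537.$$
Both inequalities are strict, so taking $\delta$ small and then $N$ large proves Theorem 1. $\square$

## References

[ABL] E. Assing, V. Blomer, J. Li, *Uniform Titchmarsh divisor problems*, arXiv:2005.13915.

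[BF] O. Balkanova, D. Frolenkov, *Non-vanishing of automorphic $L$-functions of prime power level*, arXiv:1605.02434.

[Be] S. Bettin, *The first moment of twisted Hecke $L$-functions with unbounded shifts*, Funct. Approx. Comment. Math. 60 (2019).

[DI] J.-M. Deshouillers, H. Iwaniec, *Kloosterman sums and Fourier coefficients of cusp forms*, Invent. Math. 70 (1982).

[D] S. Drappeau, *Sums of Kloosterman sums in arithmetic progressions, and the error term in the dispersion method*, Proc. London Math. Soc. 114 (2017).

[IK] H. Iwaniec, E. Kowalski, *Analytic Number Theory*, AMS, 2004.

[ILS] H. Iwaniec, W. Luo, P. Sarnak, *Low lying zeros of families of $L$-functions*, Publ. Math. IHÉS 91 (2000).

[IS] H. Iwaniec, P. Sarnak, *The non-vanishing of central values of automorphic $L$-functions and Landau–Siegel zeros*, Israel J. Math. 120 (2000).

[KS] H. Kim, P. Sarnak, *Refined estimates towards the Ramanujan and Selberg conjectures*, Appendix 2 to H. Kim, J. Amer. Math. Soc. 16 (2003).

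[KM] E. Kowalski, P. Michel, *The analytic rank of $J_0(q)$ and zeros of automorphic $L$-functions*, Duke Math. J. 100 (1999).

[L] Yu. V. Linnik, *The Dispersion Method in Binary Additive Problems*, AMS, 1963.

[MR] K. Matomäki, M. Radziwiłł, *Multiplicative functions in short intervals*, Ann. of Math. 183 (2016).

[O] OpenAI, *The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane $\Re s>7/8$*, preprint, 30 September 2026, github.com/openai/math.

[R1] D. Rouymi, *Formules de trace et non-annulation de fonctions $L$ automorphes au niveau $p^\nu$*, Acta Arith. 147 (2011).

[R2] D. Rouymi, *Mollification et non annulation de fonctions $L$ automorphes en niveau primaire*, J. Number Theory 132 (2012).
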